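# Thin Maps and the Least Rank of a Homotopy Class

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how far the rank of a $C^1$ map can be lowered by a homotopy. We prove that every map $S^m\to S^n$ with $m>n$ is homotopic to a $C^1$ map of rank at most $\lfloor m/2\rfloor+1$, and that this is optimal for every class detected by a Steenrod square. In particular, the least rank of an essential map $S^{n+1}\to S^n$ is $\lfloor (n+3)/2\rfloor$. This settles the low-rank version of Guth's h-principle for $k$-dilation, answering a question of Wenger and Young. We also give a cohomological criterion and an approximation theorem for maps between manifolds.

## 1. Introduction

The *rank* of a $C^1$ map $f$ is the largest rank of its derivative at any point. For a class $\alpha\in\pi_m(S^n)$, we set
$$\operatorname{rk}(\alpha)=\min\{\operatorname{rank} f \;:\; f\in C^1(S^m,S^n) \text{ represents }\alpha\}.$$
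An essential map to a sphere is surjective, so by Sard's theorem every smooth representative of a nonzero class has rank $n$. Sard's theorem fails for $C^1$ maps: Kaufman [Ka] mapped a cube onto a square with rank one. The number $\operatorname{rk}(\alpha)$ measures how much topology such maps can carry.

Guth [Gu] studied the closely related *$k$-dilation* $\sup|\Lambda^k df|$, which vanishes exactly when $f$ has rank less than $k$. His h-principle says that if $m>n$ and $k>(m+1)/2$, then every class in $\pi_m(S^n)$ has representatives of arbitrarily small $k$-dilation. He showed that this range is optimal for the suspended Hopf class $\eta_n\in\pi_{n+1}(S^n)$, and he asked whether essential maps of rank less than $n$ exist at all [Gu, §13.2].

Wenger and Young [WY1] found Lipschitz representatives of rank $n-1$ for all double suspensions. In their introduction, they left open whether Guth's other results can be modified to give maps of low rank. Goldstein, Hajłasz and Pankka [GHP] constructed $C^1$ representatives of $\eta_n$ of rank $n-1$ for $n\geq4$, whereas rank $n$ is needed for $n=2,3$. To our knowledge, the best bounds for $n\geq 4$ have remained
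$$\left\lfloor \tfrac{n+2}{2}\right\rfloor\leq \operatorname{rk}(\eta_n)\leq n-1 .$$

We prove the following upper bound.

**Theorem 1.1.** *If $m>n$, then $\operatorname{rk}(\alpha)\leq\lfloor m/2\rfloor+1$ for every $\alpha\in\pi_m(S^n)$.*

Recall that $\alpha$ is *detected by a Steenrod square* if $Sq^{m+1-n}$ is nonzero on the $n$-dimensional class of its mapping cone. This holds for the three Hopf maps and all their suspensions.

**Theorem 1.2.** *If $m>n$ and $\alpha\in\pi_m(S^n)$ is detected by a Steenrod square, then $\operatorname{rk}(\alpha)=\lfloor m/2\rfloor+1$. In particular,*
$$\operatorname{rk}(\eta_n)=\left\lfloor \tfrac{n+3}{2}\right\rfloor\qquad\text{for all } n\geq2 .$$
*The minimum does not decrease if Lipschitz maps are allowed.*

Thus Guth's h-principle holds with $k$-dilation equal to zero, except when $m$ is even and $k=m/2+1$. In that case the infimum zero is not attained in the class $\eta_{m-1}$.

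The starting point is an argument of Bischoff and Lee [BL, §6]. They contract a piecewise linear sphere, homologically trivial in its image, through a homotopy of rank two. Since discs cost nothing in rank, they attach discs to the image until the Hurewicz map becomes an isomorphism. White [Wh] had used a related reduction of homotopy to homology to minimize area. We carry this strategy from rank $2$ in dimension $3$ to rank $r$ in dimension $2r-1$, in two steps.

- a) In Section 3, we attach cells to the $r$-skeleton of a cubical target until a Hurewicz map becomes an isomorphism in all degrees up to $2r-1$. The result is a truncation of the Edwards–Walsh complex of dimension theory [Wa]. For a highly connected target, lifting a map to this complex is a cohomological problem.
- b) The new cells have dimension greater than $r$, so we must show that they still cost nothing in rank. This is done in Section 4. When the grid is refined by a factor $M$, a new $q$-cell needs to cover only $O(M^{q-1})$ cells of its own type, while it has room for about $M^q$. Iterating the refinement produces a map of rank $r$.

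The iteration in b) descends from [Ka] and [WY1]. Our derivative estimate, which counts how often an orbit drops to a lower stratum, is adapted from [WY2].

**A Cohomological Criterion.** Theorem 1.1 is a case of a general result, Theorem 5.1. Let $r<m\leq 2r-1$. A map from a closed $m$-manifold to a closed $(m-r)$-connected manifold is homotopic to a $C^1$ map of rank at most $r$ if and only if it vanishes on cohomology above degree $r$, with all coefficients. This fails for $m=2r$.

**Uniform Approximation.** For $m\leq 2r-1$ and an arbitrary closed target, Theorem 5.3 describes the uniform closure of the $C^1$ maps of rank at most $r$. Membership is decided on $(r+1)$-dimensional skeleta.

**Lower Bounds.** The lower bound in Theorem 1.2 uses the cycle which Guth introduced for his Steenrod square inequality. Our only change is to count ranks instead of estimating volumes. For $\eta_n$ with $n$ odd this gains one, an improvement which, to our knowledge, Guth had conjectured for $n\geq5$ (see [GHP]). For classes not detected by Steenrod squares we obtain only the upper bound.

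## 2. Thin Maps and Cohomology

We begin with the obstructions to lowering the rank. Throughout, $X$ and $N$ are closed smooth manifolds, triangulations of manifolds are smooth, and $\mathcal H^q$ denotes Hausdorff measure.

**Definition 2.1.** A Lipschitz map between manifolds is *$r$-thin* if its derivative has rank at most $r$ almost everywhere.

A $C^1$ map is $r$-thin exactly when its rank is at most $r$.

### 2.1. Vanishing Above the Rank

**Lemma 2.2.** *Let $f:X\to N$ be $r$-thin and let $q>r$. For every triangulation of $X$, we have $\mathcal H^q(f(X^{(q)}))=0$.*

*Proof.* Only the open $q$-simplices need to be considered. Embed $N$ in a Euclidean space, and work in a chart in which the simplex lies in $\mathbb R^q\times\{0\}$. By Fubini's theorem, for almost every $v$ the $q\times q$ minors of the derivative of $f(\cdot,v)$ vanish almost everywhere. Minors are weak-$*$ continuous under uniform convergence with bounded Lipschitz constants. Letting $v\to0$, we see that the minors of $f(\cdot,0)$ vanish too. The area formula finishes the proof. ∎

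**Proposition 2.3.** *Let $f:X\to N$ be $r$-thin, and let $A\subset X$ and $B\subset N$ be closed sets with $f(A)\subset B$. For $q>r$, the map $f^*:\check H^q(N,B)\to\check H^q(X,A)$ on Čech cohomology is zero, with any coefficient group.*

*Proof.* A given class is the restriction of some $u\in\check H^q(N,B')$, where $B'$ is a closed neighbourhood of $B$. Triangulate $X$ so finely that the union $A'$ of the closed simplices meeting $A$ is mapped into $B'$.

By Lemma 2.2, the compact set $Z=f(X^{(q)})$ is $\mathcal H^q$-null. It therefore has covering dimension less than $q$ [HW, Ch. VII], so $\check H^q(Z,Z\cap B')=0$. Hence $f^*u$ restricts to zero on $(X^{(q)},A'\cap X^{(q)})$. Restriction to the $q$-skeleton is injective on $H^q(X,A')$, so $f^*u=0$. ∎

### 2.2. Steenrod Squares

**Theorem 2.4.** *Let $m>n$, and let $f:S^m\to S^n$ be $r$-thin with $2r\leq m$. Then $f$ is not detected by a Steenrod square.*

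*Proof.* We use $\mathbb Z/2$ coefficients and choose basepoints preserved by $f$. Let $C=S^n\cup_f B^{m+1}$, with generators $u\in H^n(C)$ and $e\in H_{m+1}(C)$. If $m+1-n>n$, then $Sq^{m+1-n}u=0$. So we may assume that $i=2n-m-1\geq0$.

For a based space $Z$, let $\Gamma(Z)$ be the quotient of $S^i\times Z\times Z$ by the involution $(s,z,z')\mapsto(-s,z',z)$. Let $E(Z)$ be obtained from $\Gamma(Z)$ by collapsing the set where $z$ or $z'$ is the basepoint. The diagonal defines a map $\nabla:\mathbb{RP}^i\times Z\to E(Z)$, whose image we call $\Delta(Z)$.

By the construction of the Steenrod squares [Ha, §4.L], there is a class $\lambda\in H^{2n}(E(C))$ with
$$\nabla^*\lambda=\sum_j t^{n-j}\times Sq^ju,$$
where $t$ is the standard class in $H^1(\mathbb{RP}^i)$. It thus suffices to show that
$$\zeta=\nabla_*([\mathbb{RP}^i]\times e)\in H_{2n}(E(C))$$
vanishes.

The induced map $\Gamma(S^m)\to\Gamma(S^n)$ of closed manifolds is locally $\mathrm{id}\times f\times f$. It is $(i+2r)$-thin, and $i+2r<2n$. Apply Proposition 2.3, taking each closed subset to be the union of the diagonal and the collapsed set. After dualizing, we find that
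$$E(f)_*:H_{2n}(E(S^m),\Delta(S^m))\to H_{2n}(E(S^n),\Delta(S^n))\quad\text{is zero.}\tag{2.1}$$

The image of $\zeta$ in $H_{2n}(E(C),\Delta(S^n))$ comes from the class
$$\nabla_*([\mathbb{RP}^i]\times[B^{m+1},S^m])\in H_{2n}(E(B^{m+1}),\Delta(S^m)).$$
The space $E(B^{m+1})$ is contractible, and $E(S^m)$ is the Thom space of a bundle of rank $2m$. Therefore
$$H_{2n}(E(B^{m+1}),E(S^m))\cong\tilde H_{2n-1}(E(S^m))=0,$$
so this class lifts to $H_{2n}(E(S^m),\Delta(S^m))$. By (2.1), $\zeta$ vanishes in $H_{2n}(E(C),\Delta(S^n))$. Since $\Delta(S^n)$ has dimension $i+n<2n$, it follows that $\zeta=0$. ∎

## 3. The Edwards–Walsh Complex

Here we enlarge the $r$-skeleton of a cubical grid and determine the effect on homotopy groups. Fix integers $D>r\geq2$. A *cube* is a closed cell, of any dimension, of the unit grid in $\mathbb R^D$. A *box* is a product of compact intervals with integer endpoints, possibly degenerate. We write $Y$ for the $r$-skeleton of the grid.

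We write $\pi^s_*$ for reduced stable homotopy and use the Freudenthal theorem in the following form. If $Z$ is $(r-1)$-connected, then $\pi_q(Z)\to\pi^s_q(Z)$ is bijective for $q\leq2r-2$ and surjective for $q=2r-1$.

All our CW complexes will be polyhedra in which every subcomplex is a subpolyhedron. This property survives the attachment of a cell along a piecewise linear (PL) map, because mapping cylinders of simplicial maps can be triangulated relative to their ends [Co]. We use relative simplicial approximation to replace continuous extensions by PL ones.

### 3.1. Resolutions

**Definition 3.1.** Let $K\supset Y$ be a skeleton of the grid. A *resolution* of $K$ consists of

- a CW complex $W\supset Y$, with a free action of $\mathbb Z^D$ extending translation;
- finite subcomplexes $W_\sigma$ covering $W$, indexed equivariantly by the cubes of $K$;
- an equivariant cellular PL map $p:W\to K$ with $p|_Y=\mathrm{id}$ and $p(W_\sigma)\subset\sigma$.

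For a subcomplex $L\subset K$, put $W_L=\bigcup_{\sigma\subset L}W_\sigma$. We require the following.

- **(W1)** If $\dim\sigma\leq r$, then $W_\sigma=\sigma$.
- **(W2)** If $d=\dim\sigma>r$, then $W_\sigma$ is obtained from $W_{\partial\sigma}$ by attaching cells of dimensions $q$ with $\min(d+1,2r)\leq q\leq2r$. These cells *lie over* $\sigma$. Each cell outside $Y$ lies over exactly one cube.
- **(W3)** $\pi_q(W_\sigma)=0$ for $r<q\leq2r-1$.

By (W2), the $(r+1)$-skeleton of $W_L$ is $L^{(r)}$. Hence for $j\leq r-1$, the complex $W_L$ is $j$-connected whenever $L$ is. We write $(L,W_L)$ for the pair formed by the mapping cylinder of $p:W_L\to L$ and its subspace $W_L$. This pair is $r$-connected.

The cellular chains of $(L,W_L)$ in degree $q$ are $C_q(L)\oplus C_{q-1}(W_L)$, with differential $(a,b)\mapsto(\partial a+p_\#b,-\partial b)$. A cell of dimension at most $2r-1$ either lies in $Y$ or is mapped by $p$ into a cube of smaller dimension. Consequently
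$$\kappa(a,b)=a\in C_q(L,L^{(r)})$$
commutes with the differentials in degrees at most $2r$. Composing $\kappa_*$ with the stable Hurewicz map gives homomorphisms
$$h:\pi_q^s(L,W_L)\to H_q(L,L^{(r)}),\qquad q\leq2r-1 .$$
They are natural in $L$ and commute with the Mayer–Vietoris boundary maps.

**Proposition 3.2.** *For every resolution and every finite subcomplex $L\subset K$, the map $h$ is an isomorphism for all $q\leq2r-1$.*

*Proof.* Suppose first that $L$ is a cube $\sigma$. If $\dim\sigma\leq r$, both groups vanish. Otherwise they are $\pi^s_{q-1}(W_\sigma)$ and $\tilde H_{q-1}(\sigma^{(r)})$. By (W3) and the Freudenthal theorem, both vanish unless $q=r+1$. In that degree $h$ is, up to sign, the Hurewicz isomorphism $\pi_r^s(W_\sigma)\cong H_r(W_\sigma)=H_r(\sigma^{(r)})$.

In general, we induct on the number of cubes. Write $L=L'\cup\sigma$, where $\sigma$ is a maximal cube and $L'\cap\sigma=\partial\sigma$. The five lemma, applied to the two Mayer–Vietoris sequences, gives the result. ∎

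**Corollary 3.3.** *If $B\subset K$ is a box, then $\pi_q(W_B)=0$ for $r<q\leq2r-2$.*

*Proof.* We have $\pi_q(W_B)\cong\pi_q^s(W_B)\cong\pi^s_{q+1}(B,W_B)\cong H_{q+1}(B,B^{(r)})=0$. ∎

The next result supplies both of the facts behind the count in Section 4: the lower bound on dimensions in (W2), and a finiteness property.

**Proposition 3.4.** *There is a resolution of the whole grid such that $H_q(W_\sigma,W_{\partial\sigma})$ is finite whenever $\dim\sigma>r$ and $q\leq2r-1$.*

*Proof.* Start with $W=Y$. Suppose that the $(d-1)$-skeleton has been resolved, where $d>r$, and let $\sigma$ be a $d$-cube. For $r<q\leq2r-2$, Proposition 3.2 and the Freudenthal theorem give an exact sequence
$$\pi^s_{q+1}(\partial\sigma)\to H_{q+1}(\partial\sigma,\sigma^{(r)})\to\pi_q(W_{\partial\sigma})\to\pi^s_q(\partial\sigma)\to H_q(\partial\sigma,\sigma^{(r)}).$$
Each outer map is the stable Hurewicz map of the sphere $\partial\sigma$, which is surjective, followed by $H_j(\partial\sigma)\to H_j(\partial\sigma,\sigma^{(r)})$. The latter is injective for $j>r$ and bijective for $j>r+1$. It follows that
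$$\pi_q(W_{\partial\sigma})\cong\ker\big(\pi_q^s(S^{d-1})\to H_q(S^{d-1})\big)\qquad(r<q\leq2r-2).\tag{3.1}$$
This group is zero for $q\leq d-1$. For $q\geq d$ it is finite, by Serre's theorem.

Now kill $\pi_q$ for $q=\min(d,2r-1),\dots,2r-1$ in turn, by attaching $(q+1)$-cells along PL maps into the $q$-skeleton. Finitely many cells suffice, since the homotopy groups of a finite simply connected complex are finitely generated. By (3.1), the resulting complex $W_\sigma$ satisfies (W2) and (W3). Extend $p$ over each new $j$-cell with values in $\sigma^{(j)}$, which is $(j-1)$-connected. We do this for one cube in each translation class and extend equivariantly.

It remains to check finiteness. There are no relative cells of dimension at most $r+1$. For $r+1<q\leq2r-1$, the group $\pi^s_q(W_\sigma)$ is zero and $\pi^s_{q-1}(W_{\partial\sigma})$ is finite. Hence $\pi^s_q(W_\sigma,W_{\partial\sigma})$ is finite. Stable homotopy and homology agree rationally, so the finitely generated group $H_q(W_\sigma,W_{\partial\sigma})$ is finite. ∎

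From now on, $W$ denotes this resolution.

### 3.2. Lifting Maps

**Proposition 3.5.** *Let $r<m\leq2r-1$, let $\dim X=m$, and let $L$ be a finite $(m-r)$-connected subcomplex of the grid. Suppose that $f:X\to L$ induces zero on $H^q(\,\cdot\,;G)$ for all $q>r$ and all abelian groups $G$. Then $f$ is homotopic to $p\circ g$ for some $g:X\to W_L$.*

*Proof.* The pair $(L,W_L)$ is $r$-connected and $W_L$ is $(m-r)$-connected. By homotopy excision [Ha, Proposition 4.28], the map $\pi_q(L,W_L)\to\pi_q(L/W_L)$ is bijective for $q\leq m$. The quotient is $r$-connected, so these groups are stable. Thus Proposition 3.2 gives isomorphisms
$$\pi_q(L,W_L)\cong G_q:=H_q(L,L^{(r)}),\qquad q\leq m.$$

Let $P=\prod_{q=r+1}^mK(G_q,q)$. By the universal coefficient theorem, there is a map $u:(L,W_L)\to(P,*)$ whose $q$-th component induces $\kappa_*$ on $H_q$. Then $\pi_q(L,W_L)\to\pi_q(P)$ is bijective for $q\leq m$. It is surjective for $q=m+1$, because $\pi_{m+1}(P)=0$. Hence the induced map from $W_L$ to the homotopy fibre of $u$ is $m$-connected.

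By hypothesis, $u\circ f$ is null-homotopic, so $f$ lifts to the homotopy fibre. Since $\dim X=m$, it lifts further to $W_L$, up to homotopy. ∎

## 4. Subdivision and Thin Realization

Our aim here is to show that a map which lifts to $W$ can be made thin.

**Theorem 4.1.** *Let $\dim X\leq2r-1$ and let $g:X\to W$ be continuous. There is a map $F:X\to\mathbb R^D$ which is a uniform limit of $r$-thin $C^1$ maps, and which satisfies $F(x)\in\sigma$ whenever $g(x)\in W_\sigma$.*

The proof has three steps.

1. Construct a self-map $Q$ of the $(2r-1)$-skeleton of $W$ which models refinement of the grid.
2. Iterate $Q$ to obtain $F$. Near each point, $F$ either takes values in a scaled copy of $Y$ or has arbitrarily small Lipschitz constant.
3. Smooth $F$.

### 4.1. The Subdivision Map

Let $V=W^{(2r-1)}$. A $q$-cell of $V$ lying over a $d$-cube has *type* $(d,q)$. By (W2),
$$r<d\leq q-1.\tag{4.1}$$
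In each such cell, choose an affine copy of $[0,1]^q$ inside an open $q$-simplex, and call it the *core*. We make these choices equivariantly and measure lengths in a core by its standard coordinates.

We assign a *level* to each point of $V$. Points of $Y$ have level $0$. In an open cell of type $(d,q)$, interior points of the core have level $2(d+q)$, and the remaining points have level $2(d+q)-1$. All levels are less than $H=8r$.

**Lemma 4.2.** *Let $q\geq3$. Let $Z$ be a compact polyhedron obtained from a simply connected subpolyhedron $A$ by adding $q$-cubes $E_1,\dots,E_k$ along their boundaries. Let $u:([0,1]^q,\partial[0,1]^q)\to(Z,A)$ be PL on the boundary, with degree $n_i$ on $E_i$.*

*Given $\sum|n_i|$ disjoint cubes in $(0,1)^q$, there is a PL map with the same boundary values as $u$ which sends $|n_i|$ of these cubes onto $E_i$ by similarities of sign $\operatorname{sgn}n_i$, for each $i$, and which sends the rest of $[0,1]^q$ into $A$.*

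*Proof.* By the relative Hurewicz theorem, $[u]=\sum n_i[E_i]$ in $\pi_q(Z,A)$. Thus the boundary map of $u$ represents $\sum n_i[\partial E_i]$ in $\pi_{q-1}(A)$.

Define the new map on the given cubes as required. The complement of their interiors is obtained from its boundary by attaching arcs and one $q$-cell. The obstruction to mapping it into $A$ is the difference of the two classes just compared, which is zero. ∎

**Proposition 4.3.** *For every sufficiently large integer $M$, there is a PL map $Q:V\to V$ with the following properties.*

1. *We have $Q(y)=My$ for $y\in Y$, $Q(x+v)=Q(x)+Mv$ for $v\in\mathbb Z^D$, and $Q(V\cap W_\sigma)\subset W_{M\sigma}$ for every cube $\sigma$.*
2. *The interior of each core contains finitely many disjoint cubes of side $2/M$, called* windows. *Each window is mapped by a similarity onto the core of a cell of the same type.*
3. *At every point which lies neither in $Y$ nor in the interior of a window, $Q$ strictly lowers the level.*

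*Proof.* We construct a cellular map $Q$ on $W^{(q)}$ by induction, starting from $W^{(r+1)}=Y$. Along with (1)–(3), we maintain the following bound.

$(\ast_q)$ If $w,w'$ are $q$-cells of the same type, then the coefficient of $w'$ in $Q_\#w$ has absolute value at most $b_q$.

The constants $b_q$ will depend on $W$ but not on $M$.

Let $w$ be a cell of type $(d,q)$ over $\sigma$. It suffices to treat one cell in each orbit. Choose a PL retraction onto $W_\sigma^{(q-1)}$ of its union with the part of $w$ outside the open core. Define $Q$ on that part of $w$ by composing with this retraction. Its image lies in $W_{M\sigma}^{(q-1)}$, so (3) holds there.

By Corollary 3.3, $\pi_{q-1}(W_{M\sigma})=0$. We may therefore extend $Q$ over the core with values in $W^{(q)}_{M\sigma}$. We now modify this extension twice.

*Bounding the degrees.* The box $M\sigma$ contains $M^d$ cubes $\tau$ of dimension $d$, each a translate of $\sigma$. Since they are maximal in $M\sigma$, the projections
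$$C_*(W_{M\sigma})\to C_*(W_\tau,W_{\partial\tau})\cong C_*(W_\sigma,W_{\partial\sigma})=:C_*$$
are chain maps. Let $c_\tau\in C_q$ be the image of $Q_\#w$. Then $\partial c_\tau$ is the image of $Q_\#\partial w$.

Cells of $W_{\partial\sigma}$ contribute nothing to $\partial c_\tau$, because they are mapped into $W_{M\partial\sigma}$. The contribution of the cells over $\sigma$ is bounded by $(\ast_{q-1})$. So $\partial c_\tau$ belongs to a finite set independent of $M$.

By Proposition 3.4, $H_q(C_*)$ is finite. Hence the chains with boundary in that finite set form finitely many cosets of $\partial C_{q+1}$. Choose a representative of each coset, and let $b_q$ bound their coefficients, for all orbits of $q$-cells.

Adding to the extension the attaching sphere of a $(q+1)$-cell over $\tau$, with either orientation, changes $c_\tau$ by plus or minus the boundary of that cell. It changes no other $c_{\tau'}$. We can therefore arrange that every $c_\tau$ is one of the chosen representatives. This gives $(\ast_q)$.

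*Placing the windows.* Let $a$ be the number of $q$-cells over $\sigma$. The absolute values of the degrees on the cores of type $(d,q)$ now sum to at most $ab_qM^d$. By (4.1), for large $M$ we have
$$ab_qM^d\leq\lfloor M/3\rfloor^q.$$
So the open core of $w$ contains enough disjoint cubes of side $2/M$.

Let $Z=W^{(q)}_{M\sigma}$, and let $A$ be $Z$ with the open cores of type $(d,q)$ removed. Then $A$ deformation retracts to a complex whose $(r+1)$-skeleton is $(M\sigma)^{(r)}$, so $A$ is simply connected. Every point of $A$ has level less than $2(d+q)$. Lemma 4.2 now gives a PL extension which satisfies (2) and (3) and has the same chains $c_\tau$. ∎

### 4.2. Passing to the Limit

The following smoothing lemma is proved in Appendix A.

**Lemma 4.4.** *Let $M\geq2$ be an integer, let $F:X\to\mathbb R^D$ be Lipschitz, and let $U\subset X$ be open. Suppose that*

1. *every point of $U$ has a neighbourhood which $F$ maps into $M^{-j}Y$ for some $j$;*
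2. *every point of $X\setminus U$ has neighbourhoods on which the Lipschitz constant of $F$ is arbitrarily small.*

*Then $F$ is a uniform limit of $r$-thin $C^1$ maps.*

*Proof of Theorem 4.1.* A simplicial approximation of $g$ misses a point of every $2r$-cell. Push it off these cells and approximate once more. These operations keep $g(x)$ in every $W_\sigma$ containing it. So we may assume that $g$ is a PL map into $V$.

Let $Q$ be as in Proposition 4.3, and define
$$F_j=M^{-j}\,p\circ Q^j\circ g.$$
If $Q^jg(x)\in W_\tau$, then $F_i(x)\in M^{-j}\tau$ for all $i\geq j$. Hence the maps $F_j$ converge uniformly to a map $F$, and $F(x)\in\sigma$ whenever $g(x)\in W_\sigma$. Set
$$\Omega_j=\{x:Q^jg(x)\notin Y\},\qquad U=X\setminus\bigcap_j\Omega_j.$$
The sets $\Omega_j$ are open and decreasing. We check the hypotheses of Lemma 4.4.

*The derivative estimate.* Take an invariant triangulation of $V$ in which $Y$, the cores and the windows are subcomplexes. Give each simplex a Euclidean metric, invariantly, using the standard coordinates in $Y$ and in the cores. A PL curve in $V$ then has a speed at all but finitely many times, measured in the open simplex containing it.

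There are finitely many orbits of simplices. So for some $\Lambda\geq1$, the map $p$ multiplies speeds by at most $\Lambda$, and $Q$ multiplies them by at most $\Lambda M$. More precisely, $Q$ multiplies speeds by exactly $M$ in $Y$, and by exactly $M/2$ in a window.

The level never increases along an orbit of $Q$. By Proposition 4.3(3), an orbit therefore spends at most $H$ steps outside $Y$ and the windows. If $x\in\Omega_j$, at least $j-H$ of the first $j$ steps of the orbit of $g(x)$ take place in windows. Consequently, for every PL curve $\gamma$ in $X$, we have almost everywhere
$$|(F_i\circ\gamma)'|\leq\Lambda^{H+1}|(g\circ\gamma)'|.$$
If $\gamma$ lies in $\Omega_j$ and $i\geq j$, this improves to
$$|(F_i\circ\gamma)'|\leq\Lambda^{H+1}2^{H-j}|(g\circ\gamma)'|.$$
Letting $i\to\infty$, we conclude that $F$ is Lipschitz, and that it is locally $C2^{-j}$-Lipschitz on $\Omega_j$ with $C$ independent of $j$. This proves hypothesis (2).

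*The set $U$.* Let $x\in U$, say $Q^jg(x)\in Y$. The union of the cores is closed and disjoint from $Y$, and $Q(Y)\subset Y$. So for $x'$ near $x$, none of the points $Q^{j+l}g(x')$ with $0\leq l\leq H$ lies in a core. Their levels strictly decrease until they reach zero. Hence $Q^{j+H}g(x')\in Y$, and $F(x')\in M^{-j-H}Y$. Thus $U$ is open and hypothesis (1) holds. ∎

## 5. Thin Representatives of Homotopy Classes

We now combine the lifting and realization results.

### 5.1. Equivalent Conditions

**Theorem 5.1.** *Let $r<m\leq2r-1$, let $\dim X=m$, and let $N$ be $(m-r)$-connected. For a continuous map $f:X\to N$, the following are equivalent.*

- **(R) Rank Condition.** *$f$ is homotopic to a $C^1$ map of rank at most $r$.*
- **(L) Lipschitz Condition.** *$f$ is homotopic to an $r$-thin Lipschitz map.*
- **(C) Cohomology Condition.** *$f^*:H^q(N;G)\to H^q(X;G)$ is zero for all $q>r$ and all abelian groups $G$.*

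*Proof.* Clearly (R) implies (L), and (L) implies (C) by Proposition 2.3.

Assume (C). Triangulate $N$ with vertex set $\{1,\dots,D\}$, where $D>r$. Let $L$ be the set of points of $[0,1]^D$ whose largest coordinate is $1$ and whose support is a simplex. This is a subcomplex of the grid, and radial projection identifies it with $N$. Since $L$ is a retract of an open neighbourhood $O$, there is a smooth map $\varphi:O\to N$ which restricts to a homotopy equivalence on $L$.

Choose $f':X\to L$ with $\varphi\circ f'\simeq f$. Then $f'$ also satisfies (C). By Proposition 3.5, $f'\simeq p\circ g$ for some $g:X\to W_L$.

Let $F$ be given by Theorem 4.1. For each $x$, the points $F(x)$ and $pg(x)$ lie in a common cube of $L$, so $F\simeq f'$ in $L$. An $r$-thin $C^1$ map $\tilde F$ sufficiently close to $F$ is homotopic to it in $O$. Then $\varphi\circ\tilde F$ is a $C^1$ map of rank at most $r$ homotopic to $f$. ∎

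*Proof of Theorem 1.1.* Let $r=\lfloor m/2\rfloor+1$, so that $m\leq2r-1$. If $n\leq r$, any smooth representative will do. Otherwise $r<n<m$ and $m-r<r\leq n-1$, so $S^n$ is $(m-r)$-connected. Condition (C) holds because $m\neq n$, and Theorem 5.1 applies. ∎

*Proof of Theorem 1.2.* By Theorem 2.4, an $r$-thin representative satisfies $2r>m$, that is, $r\geq\lfloor m/2\rfloor+1$. Theorem 1.1 gives the reverse inequality. ∎

**Remark 5.2.** The range of dimensions in Theorem 5.1 is optimal for every $r\geq2$. The essential map $S^{2r}\to S^{2r-1}$ has an $r$-connected target and satisfies (C). By Theorem 2.4, it does not satisfy (L).

### 5.2. Uniform Approximation

**Theorem 5.3.** *Let $r\geq2$ and $\dim X\leq2r-1$. A continuous map $f:X\to N$ is a uniform limit of $C^1$ maps of rank at most $r$ if and only if, for every triangulation of $X$, its restriction to $X^{(r+1)}$ is a uniform limit of continuous maps with $\mathcal H^{r+1}$-null image.*

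*Proof.* Necessity follows from Lemma 2.2.

For sufficiency, embed $N$ in $\mathbb R^D$ with $D>r$. We will find an $r$-thin $C^1$ map $X\to\mathbb R^D$ whose distance from $f$ is bounded in terms of $D$ alone. This is enough, since we may first dilate $N$ by an arbitrarily large factor and afterwards apply the smooth retraction of a tubular neighbourhood.

Triangulate $X$ so that the image of each simplex has diameter at most $1$. Choose a map on $X^{(r+1)}$ within distance $1$ of $f$ whose image is $\mathcal H^{r+1}$-null. Push this image out of the cubes of dimensions $D,D-1,\dots,r+1$ in turn, by radial projection from interior points which it misses. Each projection is Lipschitz on the compact image, so the image stays null and the next projection exists. We obtain a map $g:X^{(r+1)}\to Y$ within distance $1+\sqrt D$ of $f$.

For a simplex $s$, let $B_s$ be the smallest box containing $g(s\cap X^{(r+1)})$. These boxes increase with $s$, and their diameters are bounded in terms of $D$. By Corollary 3.3, we can extend $g$ one skeleton at a time so that $g(s)\subset W_{B_s}$ for every $s$. The map $F$ of Theorem 4.1 then satisfies $F(s)\subset B_s$. Any $r$-thin $C^1$ map within distance $1$ of $F$ has the required property. ∎

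## Appendix A. Smoothing Thin Maps

*Proof of Lemma 4.4.* Let $S=X\setminus U$ and $\varepsilon>0$. On $U$, put $\delta(x)=\min(\varepsilon,\operatorname{dist}(x,S)^2)$, with $\delta=\varepsilon$ if $S$ is empty.

Choose a smooth function $\psi:\mathbb R\to\mathbb R$ with $\psi(t+1)=\psi(t)+1$, with $\psi=0$ on $[-\frac14,\frac14]$, and with $0\leq\psi'\leq3$. Define
$$\Psi_j(y)=M^{-j}\big(\psi(M^jy_1),\dots,\psi(M^jy_D)\big).$$
This map is $3$-Lipschitz and moves points by at most $\sqrt D\,M^{-j}$.

Let $(\chi_a)_{a\geq1}$ be a locally finite smooth partition of unity on $U$, with compact supports $K_a$ contained in $2$-bi-Lipschitz charts. The sets $M^{-j}Y$ increase with $j$. So we can choose $j_a$ with
$$F(K_a)\subset M^{-j_a}Y,\qquad 2\sqrt D\,M^{-j_a}\,(1+\|d\chi_a\|_\infty)\leq2^{-a}\min_{K_a}\delta .$$
Let $F_a$ be a mollification of $F$ near $K_a$. Take its radius less than $\frac12\min_{K_a}\delta$, and so small that $|F_a-F|<\frac14M^{-j_a}$ on $K_a$. Define
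$$\tilde F=\sum_a\chi_a\cdot(\Psi_{j_a}\circ F_a)\ \text{ on }U,\qquad \tilde F=F\ \text{ on }S.$$

Then $\tilde F$ is smooth on $U$, where $|\tilde F-F|\leq\delta\leq\varepsilon$. Since $\sum d\chi_a=0$, we have on $U$
$$d\tilde F=\sum_a\chi_a\,d(\Psi_{j_a}\circ F_a)+\sum_a(\Psi_{j_a}\circ F_a-F)\otimes d\chi_a .$$
It follows that
$$|d\tilde F_x|\leq12\operatorname{Lip}\big(F|_{B(x,\delta(x))}\big)+\delta(x).$$
By hypothesis (2), this tends to zero as $x$ approaches a point of $S$. At such a point $F$ has derivative zero. So does $\tilde F$, because $|\tilde F-F|\leq\operatorname{dist}(\cdot,S)^2$. Hence $\tilde F$ is $C^1$, with derivative zero on $S$.

Finally, fix $x\in U$, and let $j$ be the least $j_a$ with $x\in K_a$. At least $D-r$ coordinates of $F(x)$ lie in $M^{-j}\mathbb Z$. Consider one of them, with value $c$. For every $a$ with $x\in K_a$, we have $c\in M^{-j_a}\mathbb Z$, so the corresponding coordinate of $\Psi_{j_a}\circ F_a$ equals $c$ near $x$. All other $\chi_a$ vanish near $x$. Thus $D-r$ coordinates of $\tilde F$ are constant near $x$, and $d\tilde F_x$ has rank at most $r$. ∎
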